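\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\acl}{acl}
\DeclareMathOperator{\dcl}{dcl}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\Cb}{Cb}
\DeclareMathOperator{\df}{def}

\title{Regular types in separably closed fields, small products,\\ and the Zilber dichotomy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $K$ be a separably closed field of characteristic $p>0$ and finite degree of imperfection. We prove that every regular type of $K$ is locally modular or nonorthogonal to the field $K^{p^\infty}$. No assumption is made on rank or transcendence degree. The result was known for types of $U$-rank one, through the theory of Zariski geometries. Our proof does not use that theory. It passes from a non locally modular type to a bilinear map between type-definable vector spaces, and then applies a sum-product theorem for purely inseparable towers. It follows that every nontrivial regular type is nonorthogonal to the generic type of $K^{p^\infty}$, of the maximal divisible subgroup of a simple abelian variety, or of a subgroup of the additive group.
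\end{abstract}

\section{Introduction}

Let $K$ be a saturated separably closed field of characteristic $p>0$ and finite degree of imperfection $e\geq1$, and let $k=\bigcap_nK^{p^n}$. Hrushovski's proof of the function field Mordell--Lang conjecture \cite{Hr2} rests on a dichotomy for the minimal types occurring in $G^\sharp=\bigcap_np^nG(K)$, where $G$ is a semiabelian variety: such a type is locally modular or nonorthogonal to $k$. He proved this for all minimal types which are \emph{thin}, that is, of finite transcendence degree, using Zariski geometries \cite{HZ}. Delon \cite{De} extended the method to all minimal types. Non-thin minimal types were constructed by Chatzidakis and Wood \cite{CW}.

Minimal types account for only part of forking in $K$. The theory is not superstable, and Blossier \cite{Bl} found infinitely many pairwise orthogonal additive subgroups of infinite $U$-rank. Even in finite rank, Benoist, Bouscaren and Pillay \cite{BBP1} showed that $G^\sharp$ need not have relative Morley rank. The general setting for the dichotomy is that of \emph{regular} types. Forking is still a pregeometry on such a type, but no Noetherian topology or dimension theorem is available. We prove the dichotomy in this generality.

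\begin{theorem}\label{main}
Every regular type of $K$ is locally modular or nonorthogonal to the generic type of $k$.
\end{theorem}

In particular every stationary type of $U$-rank $\omega^\alpha$, $\alpha\geq1$, is locally modular. The closest earlier work in infinite rank is by Moosa, Pillay and Scanlon \cite{MPS}. They showed that a non locally modular regular type in a partial differentially closed field of characteristic $0$ is nonorthogonal to the generic type of an additive subgroup, and asked whether a field can be obtained.

A second theme is the search for a direct proof of the dichotomy. The jet spaces of Pillay and Ziegler \cite{PZ} give one under a separability hypothesis stronger than thinness, and \cite{BBP2} asks whether their approach can be made to work without it. Like \cite{PZ} and \cite{MPS} we linearize, but we need only tangent spaces, and no separability hypothesis. For thin types the proof is complete at Remark \ref{thin}.

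The paper is organized as follows. Section 2 contains background. In Section 3 we extract a large family of hypersurfaces from a non locally modular regular type. In Section 4 we measure types by transcendence degrees over the subfields of finite index of $K$. The parameter of our family has the least possible growth, and differentiation produces vector spaces $H$ and $V$ whose product grows no faster than its factors. Section 5 shows that in this situation either the product has a generic quotient, or a quotient of $V$ is finite-dimensional over a subfield of smaller degree of imperfection. It uses the minimal ratio idea of Petridis \cite{Pe} and a counting argument of Schnirelmann \cite{Sch}; for other linear analogues of additive combinatorics see \cite{BSZ,Le}. Section 6 concludes by induction on $e$, and Section 7 gives the classification of nontrivial regular types.

\section{Preliminaries}

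\subsection{Separably closed fields}

We name a $p$-basis $t_1,\dots,t_e$ and write $K_n=K^{p^n}$. If $a=\sum_{\alpha}a_\alpha^{p^n}t^\alpha$, with $0\leq\alpha_i<p^n$, then $\lambda_n(a)$ denotes the tuple $(a_\alpha)$. Parameter sets have small cardinality. The following can be found in \cite{De}.

\begin{fact}\label{scf}
(i) The theory of $K$ is stable and eliminates imaginaries. Every formula is equivalent to a Boolean combination of polynomial equations in the $\lambda_n$ of its variables.

(ii) $\acl(A)$ is the separable closure of the field generated by the $t_i$ and the $\lambda_n(A)$. It is a model.

(iii) For models $A\subseteq B$, a tuple $a$ is independent from $B$ over $A$ if and only if $A(\lambda_n(a):n\geq0)$ is linearly disjoint from $B$ over $A$. The canonical base $\Cb(a/A)$ is interdefinable with the field of definition of the ideal of $(\lambda_n(a))_n$ over $A$.

(iv) An element $a$ is generic in $(K,+)$ over a model $A$ if and only if each $\lambda_n(a)$ is algebraically independent over $A$.
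\end{fact}

A subfield $L\subseteq K$ is \emph{cofinite} if it contains some $K_n$. It is then definable and separably closed of degree of imperfection $e$. It is \emph{standard}, with exponents $(n_1,\dots,n_e)$, if
\[L=K_N(t_1^{p^{n_1}},\dots,t_e^{p^{n_e}})\qquad (N\geq n_1,\dots,n_e).\]
For $X\subseteq K^l$ let $LX$ be the $L$-span of $X$, and put $|X|_L=\dim_LLX$. If $L'\subseteq L$ are cofinite, then
\begin{equation}\label{mono}
|X|_L\leq|X|_{L'}\leq[L:L']\,|X|_L .
\end{equation}
We write $f(L)\lesssim g(L)$ if $f(L)\leq Cg(L)$ for some constant $C$ and all \emph{standard} $L$, and similarly for functions of $n$. The letters $q,Q$ always denote powers of $p$.

\begin{lemma}\label{sat}
Let $A_n$ be a $K_n$-subspace of $K^l$, with $A_{n+1}\subseteq A_n$. For each cofinite $L$ we have $L\bigcap_nA_n=LA_n$ for all large $n$.
\end{lemma}
\begin{proof}
The spaces $LA_n$ stabilize, say in dimension $d$. By saturation some $L$-independent $d$-tuple lies in every $A_n$.
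\end{proof}

We regard an iterative Hasse derivation of a field $\Sigma$ as a homomorphism $\chi:\Sigma\to\Sigma[[y]]$, $\chi(a)=\sum\chi_j(a)y^j$. Let $\partial_j$ be the $j$-th Hasse derivative in $y$. Iterativity says that $\chi(\chi_j(a))=\partial_j\chi(a)$. Suppose that $\Sigma\subseteq K$ is cofinite and that $\chi(t)=t+y$ for some $t\in\Sigma$. Put
\[\Sigma_q=\{a\in\Sigma:\chi(a)\equiv a \bmod y^q\},\qquad F=\bigcap_q\Sigma_q.\]
As usual, $\Sigma_q\supseteq\Sigma^q$, and $\Sigma=\Sigma_q(t)$ has degree $q$ over $\Sigma_q$. We call such an $F$ a \emph{field of partial constants}. It is type-definable.

\begin{lemma}\label{const}
A field of partial constants $F$ is a saturated separably closed field of degree of imperfection $e-1$, with $F^{p^\infty}=k$. The relatively definable subsets of $F^n$ are those definable in the pure field $F$.
\end{lemma}
\begin{proof}
Each $\Sigma_q$ contains a tuple $u$ such that $(t,u)$ is a $p$-basis of $\Sigma$. By saturation we can take $u$ in $F$. Comparing degrees gives $\Sigma_q=\Sigma^q(u)$. Hence, if $x\in F$ is written $\sum x_\alpha^pu^\alpha$, all $x_\alpha$ lie in $F$. Thus $u$ is a $p$-basis of $F$, and the $\lambda$-functions of $\Sigma$ restrict on $F$ to those of $F$ or to zero. Each $\Sigma_q$ is separably closed and contains $k$, so the same holds for $F$.

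Frobenius identifies $K$ with a cofinite subfield of $\Sigma$, so every definable subset of $\Sigma^n$ is definable in the field $\Sigma$. Apply Fact \ref{scf}(i) in $\Sigma$, and expand the coefficients in a basis over $F$. This describes the relatively definable sets. Saturation of $F$ follows from quantifier elimination and saturation of $K$.
\end{proof}

\subsection{Regular types}

Our reference is \cite[Chapter 7]{Pi}. Let $r$ be a nonalgebraic regular type over a model $M$, and let $D$ be its set of realizations. The elements of $M$ are treated as constants. When we enlarge $M$, we replace $r$ by its nonforking extension. Call $a$ \emph{negligible} over $A$ if every extension of $\tp(a/A)$ is orthogonal to $r$, and let $\cl(A)$ be the set of such $a$.

\begin{fact}\label{reg}
(i) $\cl$ is monotone and idempotent, and $\acl(A)\subseteq\cl(A)$.

(ii) An element of $D$ lies in $\cl(A)$ if and only if it forks with $A$. In this way $D$ is a pregeometry over any parameter set. The type $r$ is locally modular if the localization of $D$ at a point is modular.

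(iii) If $A\subseteq B$, $a\in\cl(B)$, and $a$ is independent from $B$ over $A$, then $a\in\cl(A)$.

(iv) Nonorthogonality is an equivalence relation on regular types, and it preserves local modularity.
\end{fact}

A set $X$ type-definable over $A$ is \emph{negligible} if $X\subseteq\cl(A)$. By (iii) this does not depend on $A$. If a definable homomorphism $f$ of type-definable groups has negligible kernel and image, then its domain is negligible. Indeed, given $x$, take an independent conjugate $x'$ over $\acl(Af(x))$. Then $x\in\cl(Ax')$, so $x\in\cl(Af(x))=\cl(A)$ by (iii).

For a model $C$, call $\tp(c/C)$ \emph{pure} if $\acl(Cc)\cap\cl(C)=C$. For any $A$, the type of $c$ over $\acl(Ac)\cap\cl(A)$ is pure. We recall the following standard consequence.

\begin{lemma}\label{pure}
Suppose that $\tp(c/C)$ is pure and that $c$ is independent from $B\supseteq C$ over $C$. Then $c$ is independent from $Bz$ over $C$ for every tuple $z$ in $\cl(B)$. Purity is preserved by nonforking extension and restriction.
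\end{lemma}
\begin{proof}
Let $(B_iz_i)_i$ be a Morley sequence in $\tp(Bz/\acl(Cc))$. An element $w$ of the canonical base lies in $\acl(Cc)$ and in $\cl(\bigcup B_i)$. Since $c$ is independent from $\bigcup B_i$ over $C$, we get $w\in\cl(C)$, so $w\in C$. This proves the first assertion, and with it the assertion on extensions. The assertion on restrictions is immediate.
\end{proof}

\section{A family of hypersurfaces}

In Sections 3 and 4 we assume that \emph{$r$ is not locally modular}.

\begin{lemma}\label{curve}
After enlarging $M$, there are independent $u,v\in D$, a model $C_0$ with $u,v\in C_0\subseteq\cl(uv)$, and a pure type $\sigma$ over $C_0$ of pairs from $D$, with the following property. If $(x,y)$ and $(x',y')$ are independent realizations of $\sigma$, then
\[x\notin\cl(C_0),\qquad y\in\cl(C_0x),\qquad u,v\in\cl(xyx'y').\]
\end{lemma}
\begin{proof}
As the localization at $z\in D$ is not modular, there are a finite $B\subseteq D$ containing $z$, and $x,y\in D$, such that $y\in\cl(Bx)$ but
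\begin{equation}\label{nonmod}
y\notin\cl(zz'x)\quad\text{for all }z'\in D\cap\cl(B).
\end{equation}
Then $x\notin\cl(B)$, and $x,y,z$ are independent. Let $B'=\acl(Bxy)\cap\cl(B)$ and $A=\acl(\Cb(xy/B'))$. The type $\tp(xy/A)$ is pure and $y\in\cl(Ax)$. Let $P_i=(x_i,y_i)$ be a Morley sequence in $\tp(xy/B')$. The dimension of $P_1\dots P_j$ is at most $j+|B|$, so there is a largest $w\geq1$ for which $P_1\dots P_w$ has dimension $2w$. For $i>w$ we have $y_i\in\cl(P_1\dots P_wx_i)$. Now $A$ is algebraic over the whole sequence, and $(x_i)_{i>w}$ is independent from $AP_1\dots P_w$. By Fact \ref{reg}(iii),
\begin{equation}\label{wpoints}
A\subseteq\cl(P_1\dots P_w).
\end{equation}

Suppose $w=1$. Then $z$ is independent from $A$, so some pair $(z,z')$ realizes $\tp(xy/A)$. We have $z'\in\cl(B)\cap\cl(xyz)$, and $z,z',x$ are independent. Hence $y\in\cl(zz'x)$, contrary to (\ref{nonmod}).

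So $w\geq2$. Replace $M$ by $\acl(x_1x_2P_3\dots P_w)$. Put $u=y_1$, $v=y_2$ and $C_0=\acl(AP_1\dots P_w)$, and let $\sigma$ be the nonforking extension of $\tp(xy/A)$. Apply (\ref{wpoints}) to two realizations of $\sigma$ together with $P_3,\dots,P_w$. This shows that $A$, and hence $u$ and $v$, lie in the new $\cl(xyx'y')$. The tuple $xyx'y'$ therefore has dimension $4$ over the new $M$, so its entries lie in the new $D$.
\end{proof}

\begin{proposition}\label{config}
There are $\bar u\in D^4$, a model $C$ with $\bar u\subseteq C\subseteq\cl(\bar u)$, a pure type $\tp(c/C)$, a tuple $b=(b_1,\dots,b_l)$ in $\Cb(c/C)$, and $z_0,\dots,z_l\in\dcl(c)$ such that:

(i) $z_1,\dots,z_l$ are linearly independent over $C$, and $z_0=\sum b_iz_i$;

(ii) if $c^1,c^2,c^3$ are independent realizations of $\tp(c/C)$, then $b\notin\acl(c^1c^2c^3)$.
\end{proposition}
\begin{proof}
We imitate Horner's rule. Take independent $u_1,\dots,u_4\in D$ and put $y_1=u_1$. For $i=2,3,4$ in turn, choose a conjugate $(C_0^i,\sigma_i)$ of $(C_0,\sigma)$ in which $(u,v)$ becomes $(u_i,y_{i-1})$. Let $Z_i$ be the algebraic closure of everything chosen so far, and let $(x_i,y_i)$ realize the nonforking extension of $\sigma_i$ to $Z_i$. Then $y_i\in\cl(u_1\dots u_ix_2\dots x_i)$, so $u_{i+1}$ and $y_i$ are independent when $i<4$. Put $\bar x=(x_2,x_3,x_4)$, $c=(\bar x,y_4)$, $C=\acl(\bar uc)\cap\cl(\bar u)$ and $A=\Cb(c/C)$. The $x_i$ are independent over $C$, and $y_4\in\cl(A\bar x)$.

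We claim that $\bar u\subseteq\cl(A)$. Suppose that $y_i\in\cl(Ax_2\dots x_i)$, with $i\geq2$. By purity, $(x_i,y_i)$ is independent from $A$ over $Z_i$. Let $(x',y')$ be an independent conjugate of it over $Z_iA$. Lemma \ref{curve} gives $u_i,y_{i-1}\in\cl(Ax_2\dots x_ix')$, and so $u_i,y_{i-1}\in\cl(Ax_2\dots x_{i-1})$ by Fact \ref{reg}(iii). By descending induction $\bar u\subseteq\cl(A\bar x)$, and the claim follows from Fact \ref{reg}(iii).

If $A\subseteq\acl(c^1c^2c^3)$, then $\bar u$ and the three copies of $\bar x$ would be thirteen independent elements of $D$ in the closure of twelve. So $A\not\subseteq\acl(c^1c^2c^3)$. Among the monomials in the $\lambda_n(c)$, choose a basis of their $C$-span. The coefficients expressing the other monomials in this basis generate the field of definition in Fact \ref{scf}(iii). One of these expressions therefore satisfies (i) and (ii).
\end{proof}

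We keep these data, and put
\[N_i=\acl(c^1\dots c^i),\qquad C_i=\acl(Cc^1\dots c^i)\qquad(i=1,2,3).\]

\section{Growth and tangent spaces}

Let $A$ be a model, $a\in K^m$, and $L$ a standard subfield. Let $a^L$ be the tuple of coordinates of $a$ in the $L$-basis $(t^\alpha)_{\alpha_i<p^{n_i}}$ of $K$. Let $d_L(a/A)$ be its transcendence degree over $A$. Since $A\cap L$ is an elementary subfield of $L$, the extension $L/(A\cap L)$ is separable. So $a^L$ is a smooth point of its locus over $A\cap L$. We identify the $L$-points of the tangent space there with an $L$-subspace
\[T_L(a/A)\subseteq K^m,\qquad \dim_LT_L(a/A)=d_L(a/A).\]
Thus $v\in T_L(a/A)$ means that the $L[\epsilon]$-coordinates of $a+\epsilon v$, where $\epsilon^2=0$, satisfy all the equations of $a^L$ over $A\cap L$.

If $L'\subseteq L$ is standard, each of these equations expands into equations in the $L'$-coordinates. Hence $T_{L'}\subseteq T_L$, and in particular $d_{L'}\leq[L:L']d_L$. Put
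\[T(a/A)=\bigcap_nT_{K_n}(a/A).\]
This is a $k$-vector space, type-definable over $Aa$, and $|T(a/A)|_L\leq d_L(a/A)$. By Lemma \ref{sat} it is \emph{nonzero whenever $a\notin A$}. If $A\subseteq B$ then $T_L(a/B)\subseteq T_L(a/A)$, with equality when $a$ is independent from $B$ over $A$.

\begin{lemma}\label{aclgrowth}
If $a'\in\acl(Aa)$, then $d_L(a'/A)\lesssim d_L(a/A)$.
\end{lemma}
\begin{proof}
For some $j$, $a'$ is separably algebraic over $A(w)$, where $w=\lambda_j(a)$. Choose $N$ with $K_N\subseteq L$, and let $L_0=(A\cap L)(w^L,a'^{p^N})$. The elements of $K$ with $L$-coordinates in $L_0$ form a field. It contains $A(w,a'^{p^N})$, and hence $a'$. Therefore
\[d_L(a'/A)\leq d_L(w/A)=d_{L^{p^j}}(a/A)\leq p^{ej}d_L(a/A).\qedhere\]
\end{proof}

Put $\delta_L=d_L(b/N_1)$. No non-negligible type grows more slowly.

\begin{lemma}\label{least}
If $a$ is not negligible over a model $A$, then $\delta_L\lesssim d_L(a/A)$. If $X$ is type-definable and not negligible, then $\delta_L\lesssim|X|_L$.
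\end{lemma}
\begin{proof}
There is a model $B\supseteq A$ over which $a$ forks with a realization of $r|B$. After an automorphism we may assume $B$ independent from $Cc$, where $c=c^1$. Choose realizations $a_1,\dots,a_4$ of $\tp(a/B)$, with $a_i$ forking with $u_i$ over $B$, and with $\bar a$ independent from $c$ over $BC$. Then $C\subseteq\cl(B\bar a)$.

Let $C'=\acl(B\bar ac)\cap\cl(B\bar a)$. By Lemma \ref{pure}, $c$ is independent from $C'$ over $C$. As $\tp(c/C')$ is pure, $c$ is also independent from $C$ over $C'$. So $b\in\Cb(c/C)\subseteq C'\subseteq\acl(B\bar ac)$, and
\[\delta_L=d_L(b/\acl(Bc))\lesssim d_L(\bar a/\acl(Bc))\leq4d_L(a/A).\]
For the last assertion, take $X$ type-definable over $A$ and $a\in X\setminus\cl(A)$. The space $LX$ is defined over $A$, so $d_L(a/A)\leq|X|_L$.
\end{proof}

\begin{lemma}\label{moving}
Let $i\in\{2,3\}$. Let $E$ be a nonzero $K$-subspace of $K\,T(b/N_i)$, defined over $C_i$. Then $E\neq K^l$, and the canonical parameter of $E$ is not negligible over $C_{i-1}$.
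\end{lemma}
\begin{proof}
Let $z^i_j\in N_i$ be the conjugates of the $z_j$ attached to $c^i$. Differentiating $z^i_0=\sum b_jz^i_j$ shows that $E$ lies in the hyperplane $\sum v_jz^i_j=0$. The elements $z^i_1,\dots,z^i_l$ are linearly independent over $C_{i-1}$, so this hyperplane has no nonzero point over $C_{i-1}$. Hence $E$ is not defined over $C_{i-1}$. Now use the purity of $\tp(c^i/C_{i-1})$.
\end{proof}

For a set $H$ of linear maps and a set $V$ of vectors, let $HV=\{hv:h\in H,\ v\in V\}$. Put $T=T(b/N_1)$.

\begin{proposition}\label{bilinear}
There are a type-definable set $V\subseteq K^s$, with $s\geq1$, a $K$-linear map $\pi:K^l\to K^{s'}$, and a decreasing sequence of nonzero $K_n$-subspaces $A_n\subseteq\mathrm{Hom}_K(K^s,K^{s'})$ such that:

(i) $\lambda V$ is not negligible, for any nonzero $K$-linear form $\lambda$ on $K^s$;

(ii) $\delta_{K_n}\lesssim\dim_{K_n}A_n$;

(iii) $A_nV\subseteq\pi(K_nT)$.
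\end{proposition}
\begin{proof}
Let $W=T(b/N_2)\subseteq T$. It contains $T(b/N_3)$, which is nonzero by Proposition \ref{config}(ii). The canonical parameter of $K\,T(b/N_3)$ is definable from finitely many elements of $W$. So $W$ is not negligible, by Lemma \ref{moving}.

The $K$-subspaces $E\subseteq K^l$ for which the image of $W$ in $K^l/E$ is negligible are closed under intersection. Let $E$ be the smallest. It is nonzero, contained in $KW$, and defined over $C_2$. After permuting coordinates it is the graph of a matrix $g:K^s\to K^{s'}$ over $C_2$. Let $V$ be the projection of $W\cap E$ to $K^s$. If $\lambda V$ were negligible, the hyperplane $E'\subset E$ defined by $\lambda$ would make the image of $W$ in $K^l/E'$ an extension of two negligible groups. This contradicts the choice of $E$ and proves (i).

Put $A_n=T_{K_n}(g/C_1)$. Then (ii) follows from Lemmas \ref{moving} and \ref{least}.

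Let $\pi(x,y)=y-gx$. The space $K_nT$ has a basis over $C_1$. In this basis, the matrix of the $K_n$-linear map $\pi|K_nT$ has entries which are affine functions of $g^{K_n}$ over $C_1\cap K_n$. Let $j$ be its rank. Its minors of size $j+1$ still vanish when $g$ is replaced by $g+\epsilon a$, for $a\in A_n$. This says that $(x,y)\mapsto ax$ sends the kernel of $\pi|K_nT$ into its image. The kernel contains $W\cap E$, so (iii) follows.
\end{proof}

\begin{remark}\label{thin}
If $r$ is thin, then $\delta_L$ is bounded by Lemma \ref{least}. The numbers $|T|_{K_n}$ are then eventually constant. A $K_n$-basis chosen from $T$ at that stage remains a basis at all later stages, so the coordinates of elements of $T$ lie in $k$. Thus $T$ is finite-dimensional over $k$. As $T\supseteq W$ is not negligible, $r$ is nonorthogonal to $k$. This is the case of Theorem \ref{main} used in \cite{Hr2}.
\end{remark}

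\section{Small products}

This section uses no model theory beyond saturation.

\begin{theorem}\label{sp}
Let $V$ span $K^s$, let $A_n\subseteq\mathrm{Hom}_K(K^s,K^{s'})$ be a decreasing sequence of nonzero $K_n$-subspaces, and put $H=\bigcap A_n$. Assume that
\begin{equation}\label{hyp}
|A_nV|_{K_n}\lesssim\dim_{K_n}A_n,\qquad |HV|_L\lesssim|\lambda V|_L
\end{equation}
for each nonzero $K$-linear form $\lambda$. Then one of the following holds.

(a) There are $m$ and a $K_m$-linear map $\ell:K^{s'}\to K_m$ such that $K_n\,\ell(HV)=K_m$ for all $n\geq m$.

(b) For some nonzero $\lambda$, the set $\lambda V$ spans a finite-dimensional space over a field of partial constants.
\end{theorem}

\subsection{Filtrations and tight subspaces}

Let $L'\subseteq L$ be cofinite. The ring $R=L\otimes_{L'}L$ is local Artinian with residue field $L$. Choose a composition series of ideals $R=I_0\supset I_1\supset\cdots$. It filters $K^l\otimes_{L'}L=K^l\otimes_LR$. The successive quotients are copies of $K^l$, on which the two actions of $L$ agree. If $X$ is an $L'$-subspace of $K^l$, the graded pieces of $X\otimes_{L'}L$ are $L$-subspaces $X^{(j)}$, and
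\[X^{(j)}\subseteq X^{(0)}=LX,\qquad\sum_j\dim_LX^{(j)}=\dim_{L'}X .\]

The \emph{ratio} of a nonzero $L$-space $Z$ of linear maps is $|ZV|_L/\dim_LZ$.

\begin{lemma}\label{descend}
If $Z$ is a nonzero $L'$-space of linear maps, some nonzero $L$-subspace of $LZ$ has ratio at most that of $Z$. The same holds with the roles of maps and vectors exchanged.
\end{lemma}
\begin{proof}
Let $Y=L'(ZV)$. Then $Z^{(j)}V\subseteq Y^{(j)}$ for all $j$. Sum over $j$.
\end{proof}

For a $K$-space $P$ of linear maps, let $\kappa_n(P)$ be the least ratio of a nonzero $K_n$-subspace of $A_n\cap P$, or $\infty$ if there is none. By Lemma \ref{descend} it is nondecreasing in $n$. It is bounded when $P$ is the space of all maps. Choose $P$ of least dimension $\nu$ such that
\[\kappa=\lim_n\kappa_n(P)<\infty .\]
We have $\kappa>0$, as $V$ spans $K^s$. The proper subspaces $P'\subset P$ with $\kappa_n(P')\leq4\kappa$ form a decreasing sequence of definable sets, with empty intersection. So this set is empty at some $n=m_0$.

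\emph{Replace $H$ by $H\cap P$, and replace $K^s$ and $V$ by their images modulo the common kernel of $P$.} This preserves the second hypothesis in (\ref{hyp}), and it suffices to prove (a) or (b) for the new sets.

For cofinite $L\subseteq K_{m_0}$, let $\kappa_L$ be the least ratio of a nonzero $L$-subspace of $LH$. By Lemmas \ref{sat} and \ref{descend},
\[\kappa_{m_0}(P)\leq\kappa_L\leq\kappa.\]
Call a nonzero $L$-subspace $Z\subseteq LH$ \emph{tight} if its ratio is at most $2\kappa$.

\begin{lemma}\label{tight}
There are constants $0<\alpha<\beta$ with the following property. Let $L\subseteq K_{m_0}$ be cofinite and let $Z\subseteq LH$ be tight. Then:

(i) $\dim(Z\cap P')\leq\frac12\dim Z$ for every proper $K$-subspace $P'\subset P$;

(ii) $2\alpha|V|_L\leq\dim Z\leq\beta|V|_L$;

(iii) $\dim(Zv)\geq\frac12\dim Z\geq\alpha|V|_L$ for every nonzero $v\in K^s$.
\end{lemma}
\begin{proof}
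If (i) failed, $Z\cap P'$ would have ratio less than $4\kappa$, and Lemma \ref{descend} would contradict the choice of $m_0$. Taking for $P'$ the annihilator of $v$ gives the first inequality in (iii). By (i), $Z$ contains a $K$-basis of $P$. Its common kernel is zero, so $|V|_L\leq\nu|ZV|_L\leq2\kappa\nu\dim Z$.

By (\ref{hyp}), $|HV|_{K_n}\leq C|V|_{K_n}$ for some $C$ and all $n$. Lemma \ref{descend} gives a nonzero $L$-subspace $Y\subseteq LV$ with $|HY|_L\leq C\dim Y$. For $0\neq v\in Y$ we get $\dim Z\leq2\dim(Zv)\leq2C|V|_L$.
\end{proof}

Enlarge $m_0$ so that $\kappa-\kappa_{m_0}(P)\leq\varepsilon$, where $\varepsilon=\alpha/(8p\beta)$. Put $\gamma=\alpha/\beta$.

\subsection{Simple extensions}

Once $V$ begins to grow along a simple extension, it grows at the full rate up to a fixed factor.

\begin{proposition}\label{grow}
Let $L'\subset L=L'(u)\subseteq K_{m_0}$ be cofinite, with $[L:L']=q>1$. If $|V|_{L'(u^p)}>|V|_L$, then $|V|_{L'}\geq\gamma q|V|_L$.
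\end{proposition}
\begin{proof}
Here $R=L[x]/(x^q)$ with $x=u\otimes1-1\otimes u$, and $I_j=(x^j)$. Put $d=|V|_L$ and $\varrho=|V|_{L'}/(qd)$. Let $V^{(j)}$ be the graded pieces of $L'V$, and let $S=\{j<q:V^{(j)}\neq0\}$.

Clearly $0\in S$. Choose an $L$-basis $v_1,\dots,v_d$ of $LV$ from $V$. By hypothesis some $v=\sum\varphi_iv_i\in V$ has a coefficient outside $L'(u^p)$. Then
\[v\otimes1-\sum v_i\otimes\varphi_i\equiv\Big(\sum\frac{d\varphi_i}{du}v_i\Big)x\pmod{x^2},\]
so $1\in S$. With $L_i=L'(u^{p^i})$ and $p^i\leq q$, we have $R/(x^{p^i})=L\otimes_{L_i}L$. Hence $\sum_{j<p^i}\dim V^{(j)}=|V|_{L_i}\geq\varrho p^id$ by (\ref{mono}), and $|S\cap[0,p^i)|\geq\varrho p^i$. Since $0,1\in S$, it follows that
\begin{equation}\label{schn}
|S\cap[1,h]|\geq\varrho h/(2p)\qquad(1\leq h<q).
\end{equation}

Let $Z\subseteq L'H$ have ratio $\kappa_{L'}$, and put $Y=L'(ZV)$. Then $\dim Z\leq\beta\varrho qd$, and
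\begin{equation}\label{excess}
\sum_j\big(\dim Y^{(j)}-\kappa_L\dim Z^{(j)}\big)=(\kappa_{L'}-\kappa_L)\dim Z\leq\varepsilon\beta\varrho qd .
\end{equation}
Every summand is nonnegative. Let $G$ be the set of $j$ such that $Z^{(j)}$ contains a tight subspace. By Lemma \ref{descend}, $0\in G$. For $j\notin G$ we have $\dim Y^{(j)}\geq2\kappa\dim Z^{(j)}$, so the $j$-th summand is at least $\frac12\dim Y^{(j)}$.

If $j\in G$, $i\in S$ and $i+j<q$, then $Y^{(i+j)}\supseteq Z^{(j)}V^{(i)}$ has dimension at least $\alpha d$, by Lemma \ref{tight}(iii). By (\ref{excess}), at most $2\varepsilon\beta\varrho q/\alpha=\varrho q/(4p)$ integers below $q$ lie in $(G+S)\setminus G$. On the other hand $[0,q)\setminus G$ is a disjoint union of intervals $(j,j+h]$ with $j\in G$. By (\ref{schn}) there are at least $\varrho(q-|G|)/(2p)$ such integers. So $|G|\geq q/2$, and
\[\beta\varrho qd\geq\dim Z\geq2\alpha d|G|\geq\alpha qd.\qedhere\]
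\end{proof}

\begin{corollary}\label{tower}
Let $L'\subseteq L=L'(u_1,\dots,u_e)\subseteq K_{m_0}$ be cofinite. If $L'V\cap u_iL'V\neq0$ for each $i$, then $|V|_{L'}\geq\gamma^e[L:L']\,|V|_L$.
\end{corollary}
\begin{proof}
Adjoin the $u_i$ one at a time. Consider a nontrivial step $L_2=L_0(u_i)$, and put $L_1=L_0(u_i^p)$. There is $v\neq0$ with $v,u_iv\in L_1V$. As $u_i\notin L_1$, these are independent over $L_1$ but not over $L_2$. So $|V|_{L_1}>|V|_{L_2}$, and Proposition \ref{grow} applies.
\end{proof}

\subsection{The case of positive density}

Let $f\in\{0,\dots,e\}$ be maximal such that $|V|_L/[K:L]$ is bounded away from $0$ on the standard fields with $n_i=0$ for all $i>f$.

\begin{lemma}
If $f=e$, then (a) holds.
\end{lemma}
\begin{proof}
Let $m\geq m_0$ and let $Z\subseteq K_mH$ be tight. Choose a $K_m$-linear $\ell:K^{s'}\to K_m$ for which the form $\ell(zv)$ on $Z\times K_mV$ has maximal rank. Let $Z'$ and $V'$ be its two kernels. Then $Z'V'=0$, by the usual argument (see \cite{Fl}): otherwise some $\ell'$ is nonzero on $Z'V'$, and a general member of the pencil $\ell+a\ell'$ has larger rank. So either $V'=0$, or $\dim Z'\leq\frac12\dim Z$ by Lemma \ref{tight}(iii). In both cases the rank is at least $cp^{em}$, with $c>0$ independent of $m$.

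By (\ref{mono}) the sequences $|H|_{K_n}/p^{en}$ and $|V|_{K_n}/p^{en}$ converge. Choose $m$ so large that, for all $n\geq m$, the $K_n$-codimensions of $K_nH$ in $K_mH$ and of $K_nV$ in $K_mV$ have sum less than $cp^{en}$. Let $\mu:K_m\to K_n$ be nonzero and $K_n$-linear. The $K_n$-bilinear form $\mu(\ell(hv))$ on $K_mH\times K_mV$ has the same kernels as $\ell(hv)$. So it has rank at least $cp^{en}$, and cannot vanish on $K_nH\times K_nV$. This proves (a).
\end{proof}

\subsection{Construction of a derivation}

We now assume $f<e$ and prove (b). Put $t=t_{f+1}$. Let $L(n,q)$ be the standard field with $n_1=\dots=n_f=n$, $p^{n_{f+1}}=q$, and all other exponents equal to $m_0$. Define
\[\|X\|_q=\lim_n|X|_{L(n,q)}/p^{fn}.\]
The sequence is nonincreasing in $n$, and its limit is nondecreasing in $q$. We have $\|V\|_1>0$.

\begin{lemma}\label{bounded}
(i) $\|V\|_q$, $\|H\|_q$ and $\|HV\|_q$ are bounded in $q$.

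(ii) There is $c_0>0$ such that $\|\lambda X\|_1\geq c_0$ whenever $X$ is $V$ or $H$ and $\lambda$ is a nonzero $K$-linear form on $KX$.
\end{lemma}
\begin{proof}
(i) Suppose $\|V\|_{pq_1}>\|V\|_{q_1}$ for some $q_1\geq p^{m_0}$. Apply Proposition \ref{grow} to $L(n,q_1)/L(n,q)$ for large $n$. It gives $\|V\|_q\geq\gamma(q/q_1)\|V\|_{q_1}$ for all $q>q_1$. By (\ref{mono}) this contradicts the maximality of $f$. So $\|V\|_q$ is bounded, and so is $\|HV\|_q$ by (\ref{hyp}). Evaluating on a $K$-basis contained in $V$ gives $\|H\|_q\leq s\|HV\|_q$.

(ii) Each $\|\lambda X\|_1$ is positive. For $V$ this follows from (\ref{hyp}) and $|V|_L\leq\nu|HV|_L$. For $H$ it follows from Lemma \ref{tight}(i),(ii), applied to $L(n,p^{m_0})$, and (\ref{mono}). Suppose $\|\lambda_iX\|_1\to0$. The spans of the tails of $(\lambda_i)$ stabilize at a nonzero space. A nonzero $\lambda$ in it is a combination of boundedly many $\lambda_i$ with $i$ arbitrarily large. Then $\|\lambda X\|_1=0$, a contradiction.
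\end{proof}

Let $\tau:K\to K[[y]]$ be the Hasse derivation with $\tau(t)=t+y$ which fixes the other $t_i$. The map $a\otimes c\mapsto a\tau(c)$ identifies
\[K\otimes_{L(n,q)}L(n,1)\quad\text{with}\quad K[y]/(y^q).\]
For $X\subseteq K^l$, let $\widetilde X=\widetilde X(n,q)$ be the image of $L(n,q)X\otimes L(n,1)$. It is the span of $X$ over the field $\tau(L(n,1))$, and it is stable under $\partial_j$ for $j<q$.

The \emph{size} of an $L(n,q)$-space is its dimension divided by $qp^{fn}$. For a $\tau(L(n,1))$-space this is its dimension over that field divided by $p^{fn}$. Thus the size of $\widetilde X$ tends to $\|X\|_q$ as $n\to\infty$. For $q'\leq q$, reduction modulo $y^{q'}$ maps $\widetilde X(n,q)$ onto $\widetilde X(n,q')$, and the size of its kernel tends to $\|X\|_q-\|X\|_{q'}$.

Let $X$ be $V$, or $\lambda V$ for a nonzero form $\lambda$. Let $\Phi$ be a square matrix over $K[[y]]$, of order $s$ or $1$ respectively. Define the \emph{defect}
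\[\df_q(\Phi)=\lim_n\operatorname{size}\big((\Phi\widetilde X+\widetilde X)/\widetilde X\big),\qquad\df(\Phi)=\sup_q\df_q(\Phi).\]
The limit exists, uniformly in $\Phi$, because the spaces $\widetilde X(n,q)$ decrease with $n$ and their sizes converge. It depends only on $\Phi$ modulo $y^q$, and it is nondecreasing in $q$.

\begin{lemma}\label{defect}
(i) The defects of $\Phi+\Psi$ and $\Phi\Psi$ are at most $\df(\Phi)+\df(\Psi)$, and likewise for $\df_q$.

(ii) If $\Phi$ is a series in $y^q$, then $\df(\partial_{jq}\Phi)\leq2^j\df(\Phi)$.

(iii) There is $q_0=q_0(X)$ such that, if $\Phi\equiv0\bmod y^{q_0}$ and $\df_q(\Phi)<c_0/2$, then $\Phi\equiv0\bmod y^q$.
\end{lemma}
\begin{proof}
(i) is clear. (ii) follows by induction on $j$ from the stability of $\widetilde X$ under the Hasse derivatives and the formula
\[\partial_{jq}(\Phi v)=\sum_{i\leq j}(\partial_{iq}\Phi)(\partial_{(j-i)q}v).\]
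For (iii), choose $q_0$ with $\|X\|_q-\|X\|_{q_0}<c_0/2$ for all $q$. We may assume $q>q_0$. The space $\Phi\widetilde X\cap\widetilde X$ lies in the kernel of reduction modulo $y^{q_0}$. So $\Phi\widetilde X$ has size less than $c_0$ for large $n$. But if $\Phi=y^j\Phi_0+\cdots$ with $j<q$ and $\Phi_0\neq0$, taking the coefficient of $y^j$ maps $\Phi\widetilde X$ onto $L(n,1)\Phi_0X$. By Lemma \ref{bounded}(ii) the size is then at least $c_0$.
\end{proof}

Unless stated otherwise we take $X=V$. The next lemma is where the product $HV$ is used.

\begin{lemma}\label{lift}
For some $m$ there is a ring homomorphism $\rho:K_m\to\mathrm{Mat}_s(K[[y]])$, with $\rho(\varphi)\equiv\varphi\bmod y$, which has the following property. Given $\eta>0$ and $q$, there is $m'\geq m$ such that for every $\varphi\in K_{m'}$, the matrix $\rho(\varphi)$ is a series in $y^q$ and has defect less than $\eta$. Moreover $\rho(t_i^q)=\tau(t_i^q)$ for $i>f$ and $q$ large.
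\end{lemma}
\begin{proof}
Let $\eta>0$ be small. Choose $q_1\geq q_0$, as large as we like, with $\|X\|_q-\|X\|_{q_1}<\eta$ for all $q$ and for $X=V,H,HV$. Then choose $m$ with $K_m\subseteq L(m,q_1)$ and $|X|_{L(m,q_1)}/p^{fm}<\|X\|_{q_1}+\eta$ for these $X$. Fix $\varphi\in K_m$ and $q\geq q_1$, and let $n$ be large.

Multiplication by $\varphi$ preserves $\widetilde X(m,q_1)$, in which $\widetilde X(n,q_1)$ has a quotient of size less than $\eta$. So there are $\tau(L(n,1))$-subspaces $H^0\subseteq\widetilde H(n,q)$ and $V^0\subseteq\widetilde V(n,q)$, with quotients of size less than $\eta$, and linear maps
\[H^0\to\widetilde H,\ h\mapsto h^\varphi,\qquad V^0\to\widetilde V,\ v\mapsto v^\varphi,\]
which agree with multiplication by $\varphi$ modulo $y^{q_1}$. The element $h^\varphi v-hv^\varphi$ lies in $\widetilde{HV}$ and vanishes modulo $y^{q_1}$. It therefore belongs to a fixed space of size less than $\eta$.

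If $\eta<c_0$, the constant terms of elements of $H^0$ span $P$, by Lemma \ref{bounded}(ii). Choose $h_1,\dots,h_\nu\in H^0$ whose constant terms form a basis of $P$. The matrix obtained by stacking the $h_i$ is injective modulo $y$, so it has a left inverse $J$. Let $\Phi$ be the product of $J$ with the stack of the $h_i^\varphi$. Then $\Phi\equiv\varphi\bmod y^{q_1}$. The equations $h_i^\varphi v=h_iv^\varphi$ hold on a subspace of $\widetilde V$ with quotient of size less than $(\nu+1)\eta$, and there $\Phi v=v^\varphi\in\widetilde V$. As $n$ was large, $\df_q(\Phi)<(\nu+2)\eta$.

Assume $(\nu+2)\eta<c_0/8$. By Lemma \ref{defect}(iii), these matrices are compatible as $q$ varies. Their limit $\rho(\varphi)$ is the unique matrix of defect less than $c_0/8$ which is congruent to $\varphi$ modulo $y^{q_0}$. Lemma \ref{defect}(i),(iii) shows that $\rho$ is a ring homomorphism. By uniqueness, decreasing $\eta$ or increasing $q_1$ only restricts $\rho$ to a smaller field.

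Suppose $\rho(\varphi)$ is a series in $y^{q'}$, with $q'<q_1$. Then $\partial_{q'}\rho(\varphi)$ vanishes modulo $y^{q_1}$ and has defect less than $c_0/4$, so it is zero. By induction $\rho(\varphi)$ is a series in $y^{q_1}$. Finally, for $i>f$ and $q$ large, $\tau(t_i^q)$ has defect zero and is congruent to $t_i^q$ modulo $y^{q_0}$.
\end{proof}

\begin{lemma}\label{char}
After increasing $m$, we have $\rho(\varphi)=\sum_{a=1}^w\chi^a(\varphi)\iota_a$. Here the $\iota_a\in\mathrm{Mat}_s(K)$ are nonzero orthogonal idempotents with sum $1$, and the $\chi^a:K_m\to K[[y]]$ are distinct homomorphisms. Each $\chi=\chi^a$, with coefficients $\chi_j$, satisfies
\begin{equation}\label{iter}
\chi\big(\chi_j(\varphi)^q\big)=\big(\partial_j\chi(\varphi)\big)^q\qquad(\varphi\in K_m,\ q\geq p^m).
\end{equation}
\end{lemma}
\begin{proof}
The $\partial_j$ extend to the separable closure $\Omega$ of $K((y))$. Their field of constants there is separably algebraic over $K$, so it is $K$. For $m$ large, the commuting matrices $\Phi_i=\rho(t_i^{p^m})$ are diagonalizable over $\Omega$. Let $\iota_a$ be the projections onto their common eigenspaces. For every $Q$, the $\iota_a$ are polynomials in the $\Phi_i^Q$, with coefficients rational in the $Q$-th powers of the eigenvalues. By Lemma \ref{lift}, given $q$, the $\Phi_i^Q$ are series in $y^q$ for $Q$ large. So $\partial_j\iota_a=0$ for all $j>0$, and $\iota_a\in\mathrm{Mat}_s(K)$.

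For $m'\geq m$, the ring $K_m$ is generated by $K_{m'}$ and the $t_i^{p^m}$. Also $\rho$ is scalar modulo $y^q$ on $K_{m'}$ for $m'$ large. So $\rho$ has the stated form modulo every $y^q$, and hence has this form.

Let $\lambda$ be a nonzero row of $\iota_a$. Then $\lambda\rho(\varphi)=\chi(\varphi)\lambda$. Hence the defect of $\chi(\varphi)$ on $X=\lambda V$ is at most that of $\rho(\varphi)$ on $V$. Fix $\varphi$ and $j$. The right side of (\ref{iter}) is $\partial_{jq}\chi(\varphi^q)$. By Lemmas \ref{defect}(ii) and \ref{lift}, the defects on $X$ of both sides tend to $0$ as $q\to\infty$. The two sides agree modulo $y^{q/p^m}$. By Lemma \ref{defect}(iii) they are equal for large $q$. Taking roots gives (\ref{iter}).
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{sp}]
Put $\chi=\chi^1$, and extend it to $K$ by $\chi(a)=\chi(a^{p^m})^{1/p^m}$, allowing fractional exponents and coefficients in the perfect closure. Let $\Sigma$ be the subfield of $K$ generated by $t_{f+1},\dots,t_e$ and all $\chi_j(\varphi)$, $\varphi\in K_m$. It contains $K_m$. By (\ref{iter}) and Lemma \ref{lift},
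\[\chi(\chi_j(\varphi))=\partial_j\chi(\varphi),\qquad\chi(t)=t+y,\qquad\chi(t_i)=t_i\quad(i>f+1).\]
So $\chi$ maps $\Sigma$ into $\Sigma[[y]]$ and is iterative on generators. It is therefore an iterative Hasse derivation of $\Sigma$. We will show that $|V|_{\Sigma_Q}$ is bounded.

For each $a\neq1$ choose $\varphi$ and $j$ with $\chi^a_j(\varphi)\neq\chi_j(\varphi)$, and consider
\[\partial_{jq}\rho(\varphi^q)-\rho\big(\chi^a_j(\varphi)^q\big).\]
Its $\iota_a$-component is zero by (\ref{iter}), its $\iota_1$-component is a unit, and its defect tends to $0$ as $q\to\infty$. Taking the product over $a\neq1$, we obtain a matrix $\Psi=\theta\iota_1$, with $\theta\in K[[y]]^\times$ and $\df(\Psi)<c_0/4$. Now fix $q\geq p^m,p^{m_0}$ such that $\df(\rho(\varphi))<c_0/4$ for all $\varphi\in K^q$.

Given $Q$, let $u_1,\dots,u_e$ be a $p$-basis of the field $(\Sigma_Q)^q$. Then $\chi(u_i)\equiv u_i\bmod y^{qQ}$, so $u_i\Psi\equiv\rho(u_i)\Psi$, and $\df_{qQ}(u_i\Psi)<c_0/2$. Take $n$ large and put $L'=L(n,qQ)$. The space $\Psi\widetilde V(n,qQ)$ has size at least $c_0$. It therefore contains a nonzero $v$ with both $v$ and $u_iv$ in $\widetilde V$. As $\widetilde V$ is obtained from $L'V$ by extension of scalars, $L'V\cap u_iL'V\neq0$.

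Let $L=L'(u_1,\dots,u_e)$. It contains $(\Sigma_Q)^q$. For $n$ large it is contained in $K_{m_0}$ and in $\Sigma_{qQ}$, as one checks on generators. We have $[K:L']\geq p^{fn}qQ$ and $[K:L]\leq[K:\Sigma^q]\,Q$. By Corollary \ref{tower},
\[|V|_{\Sigma_{qQ}}\leq|V|_L\leq\gamma^{-e}\frac{[K:L]}{[K:L']}|V|_{L'}\leq\gamma^{-e}[K:\Sigma^q]\big(\|V\|_{qQ}+1\big).\]
This is bounded in $Q$. So some finite subset of $V$ is a basis of $\Sigma_QV$ for all large $Q$. The coordinates of elements of $V$ in this basis lie in $\bigcap_Q\Sigma_Q$. This proves (b).
\end{proof}

\section{Proof of the dichotomy}

\begin{proof}[Proof of Theorem \ref{main}]
We use induction on $e$, allowing $e=0$. In that case $K=k$, and every nonalgebraic type is nonorthogonal to $k$.

Let $e\geq1$ and suppose that $r$ is not locally modular. Take $V$, $A_n$ and $\pi$ from Proposition \ref{bilinear}, and put $H=\bigcap A_n$. By that proposition and Lemma \ref{least}, $V$ spans $K^s$ and
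\[|A_nV|_{K_n}\leq\delta_{K_n}\lesssim\dim A_n,\qquad|HV|_L\leq|T|_L\leq\delta_L\lesssim|\lambda V|_L .\]
So Theorem \ref{sp} applies.

\emph{Case (a) is impossible.} The $K_m$-linear map $\ell\pi:K^l\to K_m$ sends $T_{K_n}(b/N_1)$ onto $K_m$ for every $n\geq m$. For each $n$, surjectivity is a Zariski open condition, over $\acl(N_1b)$, on the $K_n$-coordinates of a $K_m$-linear map $K^l\to K_m$. So it holds for all $n$ for a map $\Lambda$ which is generic over $N_1b$. Put $N=\acl(N_1\Lambda)$. Then $T_{K_n}(b/N)=T_{K_n}(b/N_1)$, so $T_{K_n}(\Lambda(b)/N)\supseteq K_m$ for all $n\geq m$. By Fact \ref{scf}(iv), $\Lambda(b)^{1/p^m}$ is generic in $K$ over $N$.

This element lies in $\cl(N\bar u)$. Every element of $K$ is a sum of two generics over $N$, so it is negligible over $N$ and eight elements of $D$. But a single element of $K$ can code nine independent realizations of $r|N$, since $\lambda_n$ is a bijection from $K$ onto the set of $p^{en}$-tuples. This contradicts Fact \ref{reg}(ii).

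\emph{Case (b).} As $\lambda V$ is not negligible, some field of partial constants $F$ is not negligible. Enlarge $M$ so that it contains the parameters of $F$ and a $p$-basis of $F$, and so that some $x\in D$ forks with a tuple $y$ from $F$. The canonical base $\Cb(y/\acl(x))$ is definable from a Morley sequence in $F$. So there is $w\in\acl(x)\setminus M$ of the form $h(\bar y)$, with $h$ definable over $M$ and $\bar y$ in $F$. By Lemma \ref{const} and elimination of imaginaries in $F$, the fibre $h^{-1}(w)$, restricted to $F$, has a code $x'$ in $F$. This code is interdefinable with $w$.

Thus $\tp(x'/M)$ is regular and nonorthogonal to $r$, so it is not locally modular. It concentrates on a power of $F$, whose induced structure is that of a pure separably closed field of degree of imperfection $e-1$. By induction it is nonorthogonal to $F^{p^\infty}=k$. Hence so is $r$.
\end{proof}

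\section{Additional remarks and questions}

1. Recall that a regular type is \emph{trivial} if, over any parameters, pairwise independent realizations of it are independent. The other regular types all come from the following groups.

\begin{corollary}
Let $r$ be a nontrivial regular type of $K$ which is orthogonal to $k$. Then $r$ is locally modular. It is nonorthogonal to the regular generic type either of $A^\sharp$, for a simple abelian variety $A$ over $K$, or of a connected type-definable subgroup of $(K,+)$.
\end{corollary}
\begin{proof}
By Theorem \ref{main}, $r$ is locally modular. In a stable theory, a nontrivial locally modular regular type is nonorthogonal to the regular generic type of a connected commutative type-definable group $G$ \cite{Hr1}. Every nontrivial image of $G$ under a definable homomorphism has the same properties. By stability $G$ lies in a definable group, and by \cite{BD} every definable group is definably isomorphic to the group of $K$-points of an algebraic group. So $G$ is Zariski dense in a connected commutative algebraic group over $K$.

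Over the algebraic closure of $K$, this algebraic group maps onto a group $S$ which is $\mathbb G_a$, $\mathbb G_m$ or a simple abelian variety. After composing with a power of Frobenius, the map is defined over $K$. Replace $G$ by its image. If $S=\mathbb G_a$ we are done. Otherwise $G\supseteq S^\sharp$, since $S^\sharp$ is the smallest Zariski dense type-definable subgroup \cite[Proposition 3.2]{BBP1}. If $G=S^\sharp$ we are done, as $\mathbb G_m^\sharp=k^\times$ is excluded. If not, $G$ has a nontrivial image in some $S(K)/p^nS(K)$. Repeat the argument with this image. It has finite exponent, so only $\mathbb G_a$ can occur.
\end{proof}

2. Finiteness of $e$ is used already in Lemma \ref{aclgrowth}, where a fixed number of $\lambda$-functions must change the growth by a bounded factor. We do not know whether Theorem \ref{main} holds in infinite degree of imperfection.

\begin{thebibliography}{99}
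\bibitem{BSZ} C. Bachoc, O. Serra and G. Z\'emor, Revisiting Kneser's theorem for field extensions, Combinatorica 38 (2018); arXiv:1510.01354.
\bibitem{BBP1} F. Benoist, E. Bouscaren and A. Pillay, Semiabelian varieties over separably closed fields, maximal divisible subgroups, and exact sequences, J. Inst. Math. Jussieu 15 (2016); arXiv:0904.2083.
\bibitem{BBP2} F. Benoist, E. Bouscaren and A. Pillay, On function field Mordell--Lang and Manin--Mumford, J. Math. Log. 16 (2016); arXiv:1404.6710.
\bibitem{Bl} T. Blossier, Subgroups of the additive group of a separably closed field, Ann. Pure Appl. Logic 134 (2005), 169--216.
\bibitem{BD} E. Bouscaren and F. Delon, Groups definable in separably closed fields, Trans. Amer. Math. Soc. 354 (2002), 945--966.
\bibitem{CW} Z. Chatzidakis and C. Wood, Minimal types in separably closed fields, J. Symbolic Logic 65 (2000).
\bibitem{De} F. Delon, Separably closed fields, in \emph{Model Theory and Algebraic Geometry}, Lecture Notes in Math. 1696, Springer, 1998, 143--176.
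\bibitem{Fl} H. Flanders, On spaces of linear transformations with bounded rank, J. London Math. Soc. 37 (1962).
\bibitem{Hr1} E. Hrushovski, Locally modular regular types, in \emph{Classification Theory}, Lecture Notes in Math. 1292, Springer, 1987.
\bibitem{Hr2} E. Hrushovski, The Mordell--Lang conjecture for function fields, J. Amer. Math. Soc. 9 (1996).
\bibitem{HZ} E. Hrushovski and B. Zilber, Zariski geometries, J. Amer. Math. Soc. 9 (1996).
\bibitem{Le} C. Lecouvey, Pl\"unnecke and Kneser type theorems for dimension estimates, Combinatorica 34 (2014); arXiv:1109.0134.
\bibitem{MPS} R. Moosa, A. Pillay and T. Scanlon, Differential arcs and regular types in differential fields, J. reine angew. Math. 620 (2008).
\bibitem{Pe} G. Petridis, New proofs of Pl\"unnecke-type estimates for product sets in groups, Combinatorica 32 (2012).
\bibitem{Pi} A. Pillay, \emph{Geometric Stability Theory}, Oxford University Press, 1996.
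\bibitem{PZ} A. Pillay and M. Ziegler, Jet spaces of varieties over differential and difference fields, Selecta Math. 9 (2003).
\bibitem{Sch} L. Schnirelmann, \"Uber additive Eigenschaften von Zahlen, Math. Ann. 107 (1933).
\end{thebibliography}

\end{document}
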